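\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Stability of the null energy condition under uniform convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

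\begin{abstract}
We prove that the null energy condition is preserved under locally uniform convergence of Lorentzian metrics, with no control on their derivatives. This is a null counterpart of Gromov's $C^0$ theorem for scalar curvature. The proof rests on a sharp comparison between the volume of a half-diamond and the areas of the light cones that sweep it out. We also obtain a formulation of the null energy condition for continuous metrics that is closed under uniform limits, and a quantitative estimate with optimal exponent.
\bigskip

\noindent
\emph{Keywords:} Lorentzian geometry, null energy condition, continuous metrics, volume comparison, light cones, backreaction
\medskip

\noindent
\emph{MSC2020:} 53C50, 53C23, 53B30, 83C05
\end{abstract}

\maketitle

\section{Introduction}

Curvature involves two derivatives of the metric, so a curvature inequality has no formal reason to survive when the metric tensors converge only uniformly. In Riemannian geometry some inequalities nevertheless do. Lower bounds on sectional and Ricci curvature survive because they can be expressed through distances and volumes. That lower bounds on scalar curvature survive is a theorem of Gromov \cite{Gro}, later reproved by Bamler \cite{Bam}, which is at the origin of the study of scalar curvature for continuous metrics.

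In general relativity, a basic curvature inequality is the \emph{null energy condition} (NEC), which asks that $\Ric(L,L)\ge0$ for every null vector $L$. It follows from each of the weak, dominant and strong energy conditions, and it is the curvature hypothesis of Penrose's singularity theorem and of Hawking's area theorem \cite{HE}. Uniform convergence is natural in this context, since it describes a spacetime that is close to a smooth model but has large curvature on small scales. Timelike Ricci lower bounds are stable under such limits, by the work of Cavalletti--Mondino \cite{CM} and Mondino--Ryborz--S\"amann \cite{MRS}. The null case is more delicate. McCann \cite{McC} showed that his synthetic NEC is not stable under pointed measured convergence, while Cavalletti--Manini--Mondino \cite{CMM1} proved stability of the NEC under $C^1_{\mathrm{loc}}$ convergence of the metrics.

To our knowledge, it has remained open whether the NEC is stable under $C^0_{\mathrm{loc}}$ convergence. Our main result shows that it is. All manifolds have dimension $n+1\ge3$, since in dimension two the NEC is vacuous.

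\begin{theorem}\label{thm:main1}
Let $g_j$ be smooth Lorentzian metrics on a manifold $M$ which satisfy the NEC and converge locally uniformly to a Lorentzian metric $g$ of class $C^2$. Then $g$ satisfies the NEC.

Suppose in addition that $\kappa_j$ are continuous symmetric $2$-tensors converging locally uniformly to $\kappa$, and that $\Ric_{g_j}(L,L)\ge\kappa_j(L,L)$ for all $g_j$-null $L$. Then $\Ric_g(L,L)\ge\kappa(L,L)$ for all $g$-null $L$.
\end{theorem}

No causality or completeness assumption is made. The theorem does not follow from the timelike results, because the $g_j$ need not have a common timelike Ricci lower bound (Example~\ref{ex:wall}). The main difficulty is that the Raychaudhuri equation is a statement about the affine parameter of null geodesics, and uniform convergence gives no direct control on this parameter.

Our argument resembles the method by which Che--Gieger--S\"amann \cite[Proposition~3.6]{CGS} prove doubling for chronological diamonds. They disintegrate the volume of a diamond along the timelike geodesics issuing from its vertex, apply the Bishop--Gromov inequality on each of these needles, and integrate. We do the same with \emph{null} needles, issuing from all points of a timelike curve. In \cite{CGS} a sectional curvature bound determines where the needles leave the diamond. Here we instead eliminate their unknown lengths, at the price of letting an area appear. Write $\Omega$ for the area of the unit sphere $\Sph^{n-1}$, and
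\[
V(a):=\frac{a^{n/(n-1)}}{n\,\Omega^{1/(n-1)}}
\]
for the volume of the ball in $\RR^n$ whose boundary has area $a$.

\begin{theorem}\label{thm:main2}
Let $(M,g)$ be a smooth globally hyperbolic spacetime satisfying the NEC, let $\Sigma$ be a smooth spacelike Cauchy hypersurface, and let $\sigma\colon[a,b]\to I^-(\Sigma)$ be a smooth future-directed timelike curve. Then
\[
\vol\Big(\big(J^+(\sigma(a))\setminus I^+(\sigma(b))\big)\cap J^-(\Sigma)\Big)\ \ge\ \int_a^b V\Big(\calH^{n-1}\big(\Sigma\cap\partial I^+(\sigma(s))\big)\Big)\,|\sigma'(s)|\,ds .
\]
Equality holds in Minkowski space if $\Sigma$ is a hyperplane and $\sigma$ is a segment orthogonal to it.
\end{theorem}

Under uniform convergence, the volume on the left is upper semicontinuous, and the least area needed to enclose a light cone section is lower semicontinuous. These are the two directions required for the inequality to pass to the limit. This leads to a condition that makes sense for continuous metrics, which we call the \emph{volumetric NEC} (Definition~\ref{def:vnec}).

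\begin{theorem}\label{thm:main3}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Smooth metrics satisfying the NEC satisfy the volumetric NEC.
\item The volumetric NEC is closed under locally uniform convergence of continuous Lorentzian metrics.
\item A continuous metric satisfying the volumetric NEC satisfies the NEC at every point where it has a second-order Taylor expansion.
\end{enumerate}
\end{theorem}

Finally, we estimate by how much a metric can violate the NEC in terms of its uniform distance to a metric that satisfies it. We denote by $\eta$ the Minkowski metric and by $\Ric^\circ$ the trace-free Ricci tensor. The NEC is equivalent to $\Ric^\circ(T,T)\ge0$ for all timelike $T$ (Lemma~\ref{lem:average}).

\begin{theorem}\label{thm:main4}
For every $\Lambda>0$ there is $C=C(n,\Lambda)$ with the following property. Let $g_0$ be a smooth Lorentzian metric on the unit ball of $\RR^{1+n}$ with $g_0(0)=\eta$, $\partial g_0(0)=0$ and $\|g_0\|_{C^8}\le\Lambda$. If $g$ is a continuous Lorentzian metric on the same ball satisfying the volumetric NEC, then
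\[
\Ric^\circ_{g_0}(\partial_t,\partial_t)\big|_0\ \ge\ -C\,\|g-g_0\|_{C^0}^{1/2}.
\]
The exponent $1/2$ cannot be increased.
\end{theorem}

Several earlier works are close to ours. Area comparison for a single light cone, in terms of its affine parameter, is due to Choquet-Bruhat--Chru\'sciel--Mart\'in-Garc\'ia \cite{CCM} and Grant \cite{Gra}; it is the input on each needle in Theorem~\ref{thm:main2}. Expansions of volumes and areas of small diamonds, like the one in Lemma~\ref{lem:expansion}, are well known \cite{GS}. For scalar curvature in dimension three, the strategy of passing a sharp inequality between volume and area to a uniform limit appears in \cite{AFNP}. Part (iii) of Theorem~\ref{thm:main3} parallels the invariance of scalar curvature bounds under perturbations of order higher than two found by Burkhardt-Guim \cite{BG}. Optimal transport formulations of the NEC were given by Ketterer \cite{Ket} and in \cite{CMM1,CMM2}. The stability theorem of \cite{CMM2} concerns null hypersurfaces equipped with a gauge function and a measure, and assumes convergence of these data.

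In the physics literature, the difference between the Einstein tensor of the limit and the limit of the Einstein tensors is called backreaction. It has been studied by Burnett \cite{Bur} and Green--Wald \cite{GW}; see \cite{HL} for a survey. Green and Wald show that the backreaction is traceless and satisfies the weak energy condition. They assume that the matter satisfies the weak energy condition, that the first derivatives of the metrics are uniformly bounded, and that certain weak limits exist. Corollary~\ref{cor:backreaction} has a weaker conclusion but needs no bound on derivatives.

Our method sees only the trace-free part of the Ricci tensor. It does not decide whether the weak and dominant energy conditions are preserved by uniform limits. It also requires the $g_j$ to satisfy the NEC exactly, rather than up to a small error.

\section{Preliminaries}

Throughout, the signature is $(-,+,\dots,+)$ and $m:=n-1\ge1$. We write $|X|=\sqrt{-g(X,X)}$ only for the velocity $X=\sigma'$ of a timelike curve; otherwise $|\cdot|$ is the Euclidean norm. The symbol $d\omega$ denotes the standard measure on $\Sph^m$, and $\calH^m$ is the Hausdorff measure of the metric induced on a spacelike hypersurface.

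\subsection{The null energy condition}

Let $B$ be a symmetric bilinear form on a Lorentzian vector space with metric $g$, and let $T$ be a unit timelike vector. Identify $\Sph^m$ with the unit sphere of $T^\perp$ and set
\[
\langle B\rangle_T:=\frac1\Omega\int_{\Sph^m}B(T+\omega,T+\omega)\,d\omega,\qquad B^\circ:=B-\frac{\tr_gB}{n+1}\,g .
\]

\begin{lemma}\label{lem:average}
We have $\langle B\rangle_T=\frac{n+1}{n}B^\circ(T,T)$. Moreover, $B$ is non-negative on null vectors if and only if $\langle B\rangle_T\ge0$ for all unit timelike $T$.
\end{lemma}

\begin{proof}
The average equals $B(T,T)+\frac1n(\tr_gB+B(T,T))$, which gives the formula. If all averages are non-negative, then $B^\circ$ is non-negative on timelike vectors, and by continuity on null vectors, where it agrees with $B$. The converse is clear.
\end{proof}

A continuous metric $g$ has a \emph{second-order Taylor expansion} at $p$ if there is a smooth metric $g_0$ near $p$ with $g-g_0=o(|x-p|^2)$ in a chart. The $2$-jet of $g_0$ at $p$ is then determined by $g$, and we set $\Ric_g|_p:=\Ric_{g_0}|_p$. This applies everywhere if $g$ is $C^2$, and almost everywhere if $g$ is $C^{1,1}$.

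For examples we use the formula
\begin{equation}\label{eq:conformal}
\Ric_{\phi^{-2}\eta}=(n-1)\frac{\partial^2\phi}{\phi}+\Big(\frac{\Box_\eta\phi}{\phi}-n\frac{\eta^{-1}(d\phi,d\phi)}{\phi^2}\Big)\eta ,
\end{equation}
where $\partial^2\phi$ is the coordinate Hessian. In particular, $\phi^{-2}\eta$ satisfies the NEC whenever $\phi>0$ is convex.

\begin{example}\label{ex:wall}
In coordinates $(t,y_1,\dots,y_n)$, let $\phi_j=1+j^{-1}(y_1^2+j^{-4})^{1/2}$. The metrics $\phi_j^{-2}\eta$ satisfy the NEC and converge locally uniformly to $\eta$. However, on $\{y_1=0\}$ we have $\Ric(\partial_t,\partial_t)=-j/\phi_j\to-\infty$.
\end{example}

\subsection{Light cones along a timelike curve}\label{ss:cones}

We use the following standard facts about smooth spacetimes \cite[Chapters 10 and 14]{ON}. A causal curve has chronologically related endpoints unless it is a null pregeodesic with no interior point conjugate to its initial point. In a globally hyperbolic spacetime, and in a convex open set, the causal relation is closed and $\partial I^+(q)=J^+(q)\setminus I^+(q)$. In a convex open set, $I^+(q)$ is the image under $\exp_q$ of the future timelike vectors in its domain.

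Let $\sigma$ be a smooth future-directed timelike curve, with a smooth orthonormal frame $e_0=\sigma'/|\sigma'|,e_1,\dots,e_n$ along it. Define
\[
\Phi(s,\omega,\lambda):=\exp_{\sigma(s)}\Big(\lambda\Big(e_0+\sum_i\omega^ie_i\Big)\Big),\qquad L:=\partial_\lambda\Phi,\qquad \omega\in\Sph^m,\ \lambda\geq 0 .
\]
We call the null geodesic $\Phi(s,\omega,\cdot)$ the \emph{ray} $(s,\omega)$. Let $Y_1,\dots,Y_m$ be the derivatives of $\Phi$ along an orthonormal basis of $T_\omega\Sph^m$. They are Jacobi fields orthogonal to $L$ that vanish at $\lambda=0$. Put
\[
A:=\big(\det g(Y_i,Y_k)\big)^{1/2},\qquad r:=A^{1/m}.
\]
Up to the first conjugate point, $r$ is smooth in $\lambda$ and positive for $\lambda>0$. The Raychaudhuri equation \cite[Section 4.2]{HE} gives there
\begin{equation}\label{eq:ray}
m\,r''+\Ric(L,L)\,r\le0,\qquad r(0)=0,\quad r'(0)=1 .
\end{equation}

\begin{lemma}\label{lem:jacobian}
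The Jacobian of $\Phi$ with respect to $ds\,d\omega\,d\lambda$ and $\vol$ is $|\sigma'|A$. If the rays from $\sigma(s)$ meet a spacelike hypersurface $\Sigma$ at the parameter $\ell(s,\omega)$, then the map $\omega\mapsto\Phi(s,\omega,\ell(s,\omega))\in\Sigma$ has Jacobian $A(s,\omega,\ell(s,\omega))$.
\end{lemma}

\begin{proof}
We have $\partial_\lambda\, g(\partial_s\Phi,L)=\frac12\partial_s\,g(L,L)=0$, so $g(\partial_s\Phi,L)=-|\sigma'|$. Since $L$ is orthogonal to itself and to the $Y_i$, the Gram determinant of $\partial_s\Phi,L,Y_1,\dots,Y_m$ is $-|\sigma'|^2A^2$. For the second claim, note that adding multiples of $L$ to the $Y_i$ does not change their Gram matrix.
\end{proof}

\section{Volume comparison along null needles}\label{s:comparison}

In this section we prove Theorem~\ref{thm:main2}. Let $(M,g)$, $\Sigma$ and $\sigma$ be as in its statement, except that we assume the NEC only on $J^+(\sigma(a))\cap J^-(\Sigma)$. Write
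\[
R:=\big(J^+(\sigma(a))\setminus I^+(\sigma(b))\big)\cap J^-(\Sigma),\qquad S_s:=\Sigma\cap\partial I^+(\sigma(s)).
\]
Each ray meets $\Sigma$ exactly once and transversally, at a parameter $\ell(s,\omega)>0$ that depends smoothly on $(s,\omega)$. The light cones may have caustics and self-intersections, so we keep only the rays in the closed set
\[
G:=\{(s,\omega):\Phi(s,\omega,\ell(s,\omega))\notin I^+(\sigma(s))\},\qquad G_s:=\{\omega:(s,\omega)\in G\}.
\]
These are our needles. Along a needle, no point with $\lambda\le\ell$ lies in $I^+(\sigma(s))$, and no point with $\lambda<\ell$ is conjugate to $\sigma(s)$.

\begin{lemma}\label{lem:needles}
The set $S_s$ consists of the endpoints of the needles from $\sigma(s)$, and
\[
\calH^m(S_s)\le\int_{G_s}r(\ell)^m\,d\omega,\qquad
\vol(R)\ge\int_a^b\int_{G_s}\int_0^{\ell}r^m\,d\lambda\,d\omega\,|\sigma'|\,ds .
\]
\end{lemma}

\begin{proof}
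Every point of $J^+(\sigma(s))\setminus I^+(\sigma(s))$ lies on a ray from $\sigma(s)$. This gives the description of $S_s$, and the first inequality follows from the area formula and Lemma~\ref{lem:jacobian}.

The needles lie in $R$, because $I^+(\sigma(b))\subset I^+(\sigma(s))$. For the second inequality it therefore suffices to show that $\Phi$ is injective on $\{(s,\omega)\in G,\ 0<\lambda<\ell\}$. Suppose that $x$ is an interior point of the needles $(s,\omega)$ and $(\tilde s,\tilde\omega)$. If $s<\tilde s$, then $\sigma(s)\ll\sigma(\tilde s)\le x$, which is impossible. By symmetry, $s=\tilde s$. If the tangents at $x$ were not parallel, then following one needle to $x$ and the other from $x$ to $\Sigma$ would put the endpoint of the latter in $I^+(\sigma(s))$. So both needles lie on the same null geodesic. By causality this geodesic passes through each point only once, and hence the parameters agree.
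\end{proof}

Next comes the one-dimensional estimate. Its remainder term will be needed only in Section~\ref{s:lower}. Set
\begin{equation}\label{eq:weight}
w_\ell(\lambda):=\frac{\lambda(\ell^n-\lambda^n)}{mn},\qquad\text{so that}\qquad\int_0^\ell w_\ell\,d\lambda=\frac{\ell^{n+2}}{2m(n+2)} .
\end{equation}

\begin{lemma}\label{lem:oneD}
Along each needle we have $r(\ell)\le\ell$ and $\int_0^\ell r^m\,d\lambda\ge\ell\, r(\ell)^m/n$. Moreover,
\[
d(s,\omega):=\int_0^\ell r^m\,d\lambda-\frac{r(\ell)^n}{n}\ \ge\ \Big(\frac{r(\ell)}{\ell}\Big)^n\int_0^\ell w_\ell\,\Ric(L,L)\,d\lambda\ \ge\ 0 .
\]
\end{lemma}

\begin{proof}
Let $\rho=r/\lambda$ and $\rho_1=\rho(\ell)$. Since $(\lambda^2\rho')'=\lambda r''$, inequality \eqref{eq:ray} gives
\begin{equation}\label{eq:rho}
-\rho'(\lambda)\ge\frac1{m\lambda^2}\int_0^\lambda\mu^2\rho(\mu)\Ric(L,L)(\mu)\,d\mu\ge0 .
\end{equation}
Thus $\rho$ is non-increasing from $\rho(0)=1$, which proves the first two claims. Integrating by parts, and using $\rho^{m-1}\ge\rho_1^m$, we get
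\[
d=\frac mn\int_0^\ell\lambda^n\rho^{m-1}(-\rho')\,d\lambda+\frac{\ell^n}{n}\rho_1^m(1-\rho_1)\ \ge\ \frac{\rho_1^m}{n}\int_0^\ell(m\lambda^n+\ell^n)(-\rho')\,d\lambda .
\]
Now insert \eqref{eq:rho}, estimate $\rho(\mu)\ge\rho_1$, and change the order of integration. The result follows from $\int_\mu^\ell(m\lambda^n+\ell^n)\lambda^{-2}\,d\lambda=(\ell^n-\mu^n)/\mu$.
\end{proof}

We can now prove Theorem~\ref{thm:main2} in a sharper form. The function $s\mapsto\calH^m(S_s)$ is Borel, since the $S_s$ are the slices of a compact subset of $[a,b]\times\Sigma$.

\begin{theorem}\label{thm:comparison}
Under the assumptions of this section,
\[
\vol(R)-\int_a^bV\big(\calH^m(S_s)\big)\,|\sigma'|\,ds\ \ge\ \int_a^b\int_{G_s}d(s,\omega)\,d\omega\,|\sigma'|\,ds\ \ge\ 0 .
\]
\end{theorem}

\begin{proof}
The measure of $G_s$ is at most $\Omega$. By Lemma~\ref{lem:needles} and H\"older's inequality,
\[
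V\big(\calH^m(S_s)\big)\le\frac1{n\,\Omega^{1/m}}\Big(\int_{G_s}r(\ell)^m\,d\omega\Big)^{n/m}\le\int_{G_s}\frac{r(\ell)^n}{n}\,d\omega .
\]
Integrate in $s$, subtract from the volume bound of Lemma~\ref{lem:needles}, and apply Lemma~\ref{lem:oneD}.
\end{proof}

In the Minkowski configuration of Theorem~\ref{thm:main2}, all rays are needles, $r=\lambda$, and $\ell$ is independent of $\omega$. Hence equality holds.

\section{The null energy condition for continuous metrics}

In this section we prove Theorems~\ref{thm:main3} and~\ref{thm:main4}. We first turn Theorem~\ref{thm:main2} into a functional on continuous metrics, and then compute this functional near a smooth metric.

\subsection{The deficit of a continuous metric}

We work in coordinates $x=(t,y)\in\RR\times\RR^n$, and fix from now on
\[
Q:=[-1,1]\times\overline{B}_2(0),\qquad\Sigma:=\{1\}\times B_2(0),\qquad\sigma(s):=(s,0).
\]
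For a field $h$ of bilinear forms, $\|h\|$ denotes the supremum over $Q$ of its Euclidean operator norm. Let $\calG$ be the set of continuous metrics $g$ on $Q$ with $\|g-\eta\|<1/100$, time-oriented by $\partial_t$. If $X=(1,v)$ is causal for such a metric, then $|v|<1.02$ and $|X|^2<2.1$. In particular, causal curves are graphs over $t$, and those starting at $\sigma(s)$ with $s\ge-1/2$ stay in $\{|y|<1.6\}$.

For $g\in\calG$ and $|s|\le 3/4$, let $I_g(s)$ be the set of endpoints of piecewise smooth future-directed $g$-timelike curves in $Q$ starting at $\sigma(s)$. This set is open in $Q$ and decreases with $s$. Causality is subtle for continuous metrics \cite{CG}, so we also use the outer future
\[
J_g(s):=\bigcap_{\theta}I_{g-\theta\,dt^2}(s),
\]
where $\theta>0$ ranges over the values for which $g-\theta\,dt^2\in\calG$. As a substitute for the area of the light cone section we take
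\[
a_g(s):=\sup_K\,\inf_E\ \calH^m_g(\partial E).
\]
Here $K$ ranges over the compact subsets of $\Sigma\cap I_g(s)$, and $E$ over the relatively compact open subsets of $\Sigma$ that contain $K$. The function $a_g$ is non-increasing and bounded on $[0,1/2]$.

\begin{definition}\label{def:vnec}
The \emph{deficit} of $g\in\calG$ is
\[
D(g):=\vol_g\big(J_g(0)\setminus I_g(\tfrac12)\big)-\int_0^{1/2}V(a_g(s))\,|\sigma'(s)|_g\,ds .
\]
A continuous Lorentzian metric $g$ on $M$ satisfies the \emph{volumetric NEC} if $D(c\,\varphi^*g)\ge0$ for every $c>0$ and every smooth embedding $\varphi$ of a neighbourhood of $Q$ into $M$ such that $c\,\varphi^*g\in\calG$.
\end{definition}

\begin{lemma}\label{lem:smooth}
Let $g\in\calG$ be smooth in a neighbourhood of $Q$ and satisfy the NEC on $Q$. Then, in the notation of Section~\ref{s:comparison},
\[
D(g)\ge\int_0^{1/2}\int_{G_s}d(s,\omega)\,d\omega\,|\sigma'|\,ds\ge0 .
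\]
\end{lemma}

\begin{proof}
Using a cut-off function, extend $g|_Q$ to a smooth metric on $\RR^{1+n}$ that is everywhere within $1/100$ of $\eta$. This metric is globally hyperbolic, the level sets of $t$ are Cauchy hypersurfaces, and $J^+(\sigma(0))\cap\{t\le1\}\subset Q$. Apply Theorem~\ref{thm:comparison} to $\sigma|_{[0,1/2]}$ and $\{t=1\}$. Causal geodesics of $g$ are timelike for $g-\theta\,dt^2$, so $R\setminus\{\sigma(0)\}\subset J_g(0)\setminus I_g(\frac12)$. Taking $E=\Sigma\cap I_g(s)$ shows that $a_g(s)\le\calH^m(S_s)$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:usc}
If $g_j,g\in\calG$ and $\|g_j-g\|\to0$, then $\limsup_jD(g_j)\le D(g)$.
\end{lemma}

\begin{proof}
Fix a small $\theta>0$. Since $|X|^2\le3\,dt(X)^2$ for causal $X$, for large $j$ we have
\[
I_{g+\theta\,dt^2}(s)\subset I_{g_j}(s),\qquad J_{g_j}(s)\subset I_{g-\theta\,dt^2}(s).
\]
As $\theta\searrow0$, the open sets $I_{g+\theta\,dt^2}(s)$ increase to $I_g(s)$, and the sets $I_{g-\theta\,dt^2}(s)$ decrease to $J_g(s)$. The volume densities converge uniformly. Hence the volume term in $D$ is upper semicontinuous.

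The first inclusion also shows that each compact $K\subset\Sigma\cap I_g(s)$ lies in $I_{g_j}(s)$ for large $j$. Since $\calH^m_{g_j}\ge(1-o(1))\calH^m_g$ on $\Sigma$, we get $\liminf_ja_{g_j}(s)\ge a_g(s)$. Fatou's lemma finishes the proof.
\end{proof}

\subsection{The deficit near a smooth metric}\label{ss:near}

Let $g_0$ be as in Theorem~\ref{thm:main4}. For a tensor field $h$ near the origin, write $h^\eps(x):=h(\eps x)$ componentwise. We allow $\eps$ to have either sign. If $h$ is a metric and $\eps\neq0$, then $h^\eps$ is $\eps^{-2}$ times the pull-back of $h$ under $x\mapsto\eps x$, so that $\Ric_{h^\eps}=\eps^2(\Ric_h)^\eps$ for smooth $h$. In this subsection $|\eps|\le\eps_0$, where $\eps_0$ is small. All constants, including $\eps_0$, depend only on $n$ and $\Lambda$.

On any fixed ball, $g_0^\eps-\eta$ is $O(\eps^2)$ in $C^8$. We may therefore assume that $g_0^\eps\in\calG$ and $\|\partial_tg_0^\eps\|\le1/100$. By the proof of Whitehead's theorem, we may also assume that the Euclidean ball of radius $3$, which contains $Q$, is a convex set for $g_0^\eps$.

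Form $\Phi$, $A$ and $\ell$ for $g_0^\eps$, using the Gram--Schmidt frame along $\sigma$. For $s\in[-\frac14,\frac34]$, the set $\Sigma\cap I_{g_0^\eps}(s)$ is bounded by the embedded sphere $\omega\mapsto\Phi(s,\omega,\ell)$. This sphere is $C^2$-close to the round one of radius $1-s$. Define
\[
v^\eps(s):=\int_{\Sph^m}\int_0^\ell A\,d\lambda\,d\omega,\qquad a^\eps(s):=\int_{\Sph^m}A(\ell)\,d\omega,\qquad
F(\eps):=\int_0^{1/2}\big(v^\eps-V(a^\eps)\big)\,|\sigma'|_{g_0^\eps}\,ds .
\]
By smooth dependence of geodesics on parameters, these are smooth functions of $(\eps,s)$, including at $\eps=0$, with uniform $C^4$ bounds.

\begin{lemma}\label{lem:expansion}
Let $\bar R:=\langle\Ric_{g_0}|_0\rangle_{\partial_t}$. Then
\[
F(\eps)=c_n\bar R\,\eps^2+O(|\eps|^3),\qquad F(\eps)+F(-\eps)=2c_n\bar R\,\eps^2+O(\eps^4),
\]
where
\begin{equation}\label{eq:cn}
c_n:=\frac{\Omega}{2m(n+2)}\int_0^{1/2}(1-s)^{n+2}\,ds>0 .
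\end{equation}
\end{lemma}

\begin{proof}
Write $L_\omega=(1,\omega)$ and $\ell_0=1-s$. Since $g_0^\eps=\eta+O(\eps^2)$, there is a smooth function $\beta(s,\omega)$ with $\ell=\ell_0(1+\eps^2\beta)+O(|\eps|^3)$. The curvature of $g_0^\eps$ is $\eps^2$ times that of $g_0$ at the origin, up to $O(|\eps|^3)$. So the Jacobi equation gives
\[
A=\lambda^m\Big(1-\frac{\eps^2\lambda^2}{6}\Ric_{g_0}|_0(L_\omega,L_\omega)+O(|\eps|^3)\Big).
\]
Let $\bar\beta(s)$ be the mean of $\beta(s,\cdot)$. Up to errors of order $|\eps|^3$,
\begin{align*}
v^\eps&=\Omega\Big(\frac{\ell_0^n}{n}+\eps^2\ell_0^n\bar\beta-\frac{\eps^2\ell_0^{n+2}\bar R}{6(n+2)}\Big),\\
a^\eps&=\Omega\,\ell_0^m\Big(1+m\eps^2\bar\beta-\frac{\eps^2\ell_0^2\bar R}{6}\Big),\\
V(a^\eps)&=\Omega\Big(\frac{\ell_0^n}{n}+\eps^2\ell_0^n\bar\beta-\frac{\eps^2\ell_0^{n+2}\bar R}{6m}\Big).
\end{align*}
The terms with $\bar\beta$ cancel in $v^\eps-V(a^\eps)$, and $\frac1{6m}-\frac1{6(n+2)}=\frac1{2m(n+2)}$. As $|\sigma'|=1+O(\eps^2)$, the first formula follows. The second follows from the first and Taylor's theorem, since the cubic terms cancel.
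\end{proof}

The next result is the key estimate. Its error term involves only the uniform distance between the two metrics.

\begin{proposition}\label{prop:key}
If $g\in\calG$ and $\|g-g_0^\eps\|\le\delta$ with $0<\delta\le1/200$, then $D(g)\le F(\eps)+C\delta$.
\end{proposition}

Before proving it, we compare the futures of the two metrics.

\begin{lemma}\label{lem:futures}
If $g\in\calG$ and $\|g-g_0^\eps\|\le\delta$ with $0<\delta\le1/100$, then for $s\in[0,\frac12]$,
\[
I_{g_0^\eps}(s+4\delta)\subset I_g(s)\subset I_{g_0^\eps}(s-4\delta).
\]
\end{lemma}

\begin{proof}
Let $(t,y(t))$, $t\in[t_0,t_1]\subset[0,1]$, be a curve starting on $\sigma$ that is timelike for one of the two metrics. Stretch it in time, keeping its final point fixed:
\[
t\mapsto\big(t-4\delta(t_1-t),\,y(t)\big).
\]
The new curve starts on $\sigma$ at a time not earlier than $t_0-4\delta$. It suffices to check that it is timelike for both metrics.

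Its velocity is $\tilde X=X+4\delta\,\partial_t$, where $X=(1,y')$. At the original point, $g_0^\eps(X,X)\le2.1\delta$. The point has moved by at most $4\delta$ in the $t$-direction, so at the new point $g_0^\eps(X,X)\le2.2\delta$. Since $g_0^\eps(X,\partial_t)<-0.98$ and $g_0^\eps(\partial_t,\partial_t)<0$, we obtain $g_0^\eps(\tilde X,\tilde X)<-5\delta$. Finally $|\tilde X|^2<3$, so $g(\tilde X,\tilde X)<-2\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We start with the volume. Apply Lemma~\ref{lem:futures} to $g$, and to $g-\theta\,dt^2$ with a small $\theta\le\delta/4$. This gives
\[
J_g(0)\setminus I_g(\tfrac12)\subset I_{g_0^\eps}(-5\delta)\setminus I_{g_0^\eps}(\tfrac12+4\delta).
\]
Each point $x$ of the right-hand side lies on the $g_0^\eps$-light cone of $\sigma(s)$, where $s=\sup\{\tilde s:\sigma(\tilde s)\ll x\}\in[-5\delta,\frac12+4\delta]$. By Lemma~\ref{lem:jacobian}, and since $\vol_g\le(1+C\delta)\vol_{g_0^\eps}$,
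\begin{equation}\label{eq:volbound}
\vol_g\big(J_g(0)\setminus I_g(\tfrac12)\big)\le\int_0^{1/2}v^\eps\,|\sigma'|_{g_0^\eps}\,ds+C\delta .
\end{equation}

We turn to the area. Fix $s\in[0,\frac12]$ and let $K$ be the closure of $\Sigma\cap I_{g_0^\eps}(s+5\delta)$. Then $K\subset I_{g_0^\eps}(s+4\delta)\subset I_g(s)$. The boundary $\partial K$ is $C^2$-close to a round sphere, and the metric induced by $g_0^\eps$ on $\Sigma$ is $C^1$-close to the Euclidean one. Hence the Euclidean dilates of $\partial K$ foliate $\Sigma\setminus K$ and have positive mean curvature for this metric. In other words, their outward unit normal field $Z$ has positive divergence.

Let $E\supset K$ be open and relatively compact in $\Sigma$, with $\calH^m(\partial E)<\infty$. Then $E$ has finite perimeter, with reduced boundary contained in $\partial E$ \cite[Chapter 3]{AFP}. The divergence theorem for $Z$ on $E\setminus K$ yields
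\[
\calH^m_{g_0^\eps}(\partial E)\ge\calH^m_{g_0^\eps}(\partial K)=a^\eps(s+5\delta).
\]
Therefore $a_g(s)\ge(1-C\delta)\,a^\eps(s+5\delta)\ge a^\eps(s)-C\delta$. Together with \eqref{eq:volbound} and $|\sigma'|_g\ge|\sigma'|_{g_0^\eps}-C\delta$, this proves the proposition.
\end{proof}

\subsection{Stability and the quantitative estimate}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
Part (i) is Lemma~\ref{lem:smooth}. For (ii), let $g_j\to g$ locally uniformly and suppose that $c\,\varphi^*g\in\calG$. Then $c\,\varphi^*g_j\in\calG$ for large $j$, and Lemma~\ref{lem:usc} applies.

For (iii), let $g_0$ be a smooth metric that agrees with $g$ to second order at $p$, and let $T$ be a unit timelike vector at $p$. Choose $g_0$-normal coordinates centred at $p$ with $\partial_t=T$. After a constant rescaling of the metrics and the coordinates, we may assume that they are defined on the closed unit ball. Then $\|g^\eps-g_0^\eps\|=o(\eps^2)$. By Proposition~\ref{prop:key} and Lemma~\ref{lem:expansion},
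\[
0\le D(g^\eps)\le c_n\langle\Ric_{g_0}|_p\rangle_T\,\eps^2+o(\eps^2).
\]
Thus $\langle\Ric_{g_0}|_p\rangle_T\ge0$ for every $T$, and we conclude by Lemma~\ref{lem:average}.
\end{proof}

The three parts of Theorem~\ref{thm:main3} together give the first statement of Theorem~\ref{thm:main1}.

\begin{proof}[Proof of Theorem~\ref{thm:main4}]
Let $\delta>0$ be any upper bound for $\|g-g_0\|_{C^0}$. The curvature of $g_0$ at the origin is bounded in terms of $n$ and $\Lambda$, so we may assume that $\delta$ is small. Put $\eps=\delta^{1/4}$. Then $g^{\pm\eps}\in\calG$, and Proposition~\ref{prop:key} and Lemma~\ref{lem:expansion} give
\[
0\le D(g^\eps)+D(g^{-\eps})\le2c_n\bar R\,\eps^2+C(\eps^4+\delta).
\]
Hence $\bar R\ge-C\delta^{1/2}$, which is the claim by Lemma~\ref{lem:average}. The optimality of the exponent is shown in the next example.
\end{proof}

\begin{example}
For $0<\alpha\le\frac12$, let $\phi(t)=1-\alpha t^2+t^4$ and $g_0=\phi^{-2}\eta$. These metrics satisfy the hypotheses of Theorem~\ref{thm:main4} with a common $\Lambda$. By \eqref{eq:conformal} and Lemma~\ref{lem:average},
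\[
\Ric^\circ_{g_0}(\partial_t,\partial_t)\big|_0=-\frac{2n(n-1)}{n+1}\,\alpha .
\]
The convex envelope of $\phi$ differs from $\phi$ by at most $\alpha^2/4$. Mollifying it gives a smooth convex function $\tilde\phi(t)$ with $|\tilde\phi-\phi|\le\alpha^2$ on $[-1,1]$. Then $g=\tilde\phi^{-2}\eta$ satisfies the NEC and $\|g-g_0\|_{C^0}\le C\alpha^2$. Letting $\alpha\to0$ rules out every exponent larger than $1/2$.
\end{example}

\section{Lower bounds and backreaction}\label{s:lower}

It remains to prove the second statement of Theorem~\ref{thm:main1}. For this we use the remainder term in Lemma~\ref{lem:oneD}, and so we need information about the affine parameter after all. We obtain it, for most needles, from the fact that Theorem~\ref{thm:main2} is almost an equality for metrics that are uniformly close to $\eta$.

\begin{proposition}\label{prop:lower}
Let $g_k\in\calG$ be smooth near $Q$, satisfy the NEC on $Q$, and converge uniformly to $\eta$. Let $\eps_k>0$, and let $B_k$ be continuous symmetric $2$-tensors on $Q$ converging uniformly to a constant tensor $B$. If $\Ric_{g_k}(L,L)\ge\eps_k^2B_k(L,L)$ for all $g_k$-null $L$, then
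\[
\liminf_{k\to\infty}\eps_k^{-2}D(g_k)\ge c_n\langle B\rangle_{\partial_t},
\]
where $c_n$ is given by \eqref{eq:cn}.
\end{proposition}

\begin{proof}
Extend $g_k$ as in Lemma~\ref{lem:smooth}. We suppress $k$ from the notation, and $o(1)$ refers to $k\to\infty$. For $0\le s<c\le1$, let $\ell^c$ and $G^c$ be the objects of Section~\ref{s:comparison} for the hypersurface $\{t=c\}$. Thus $\ell=\ell^1$, $G=G^1$, and $G_s\subset G^c_s$. Let $r^c:=r(\ell^c)$ on $G^c$ and $r^c:=0$ elsewhere.

\emph{Step 1: the endpoints of the needles.} By uniform convergence, $I^+(\sigma(s))\cap\{t=c\}$ lies between two balls centred on $\sigma$ with radii $(1\pm o(1))(c-s)$. So a needle in $G^c$ ends at a point $(c,y)$ with $|y|\ge(1-o(1))(c-s)$. Let $\theta^c:=y/|y|$. Every half-line in $\{t=c\}$ starting at $\sigma(c)$ meets $\partial I^+(\sigma(s))$, so $\theta^c$ maps $G^c_s$ onto $\Sph^m$. By Lemma~\ref{lem:jacobian}, its Jacobian is at most $(1+o(1))(r^c)^m/(c-s)^m$. The area formula now gives, uniformly in $s$ and for every continuous $f\ge0$ on $\Sph^m$,
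\begin{equation}\label{eq:projection}
\int_{G^c_s}f(\theta^c)\,(r^c)^m\,d\omega\ge(1-o(1))\,(c-s)^m\int_{\Sph^m}f\,d\omega .
\end{equation}

\emph{Step 2: the affine parameter.} Fix $0<b<c$. The volume of the region $R$ for $\sigma|_{[0,b]}$ and $\{t=c\}$ converges to its Minkowski value $\frac\Omega n\int_0^b(c-s)^n\,ds$. Lemmas~\ref{lem:needles} and~\ref{lem:oneD} therefore imply
\begin{equation}\label{eq:upper}
\int_0^b\int_{\Sph^m}(r^c)^m\ell^c\,d\omega\,ds\le\Omega\int_0^b(c-s)^n\,ds+o(1).
\end{equation}
Consider the function
\[
\Psi:=(r^c)^m(\ell^c-r^c)+\Big[(r^c)^n-\frac nm(c-s)(r^c)^m+\frac1m(c-s)^n\Big].
\]
Its first term is non-negative by Lemma~\ref{lem:oneD}. By Young's inequality the bracket is non-negative, and it vanishes only for $r^c=c-s$. From \eqref{eq:upper}, from \eqref{eq:projection} with $f=1$, and from $1-\frac nm+\frac1m=0$, we get $\int_0^b\int_{\Sph^m}\Psi\,d\omega\,ds\to0$. Since $b<c$ was arbitrary,
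\begin{equation}\label{eq:inmeasure}
r^c\to c-s\quad\text{and}\quad\ell^c\to c-s\qquad\text{in measure on }[0,c)\times\Sph^m .
\end{equation}
In particular, the complement of $G^c$ has measure $o(1)$. Moreover, \eqref{eq:upper} bounds $(r^1)^m$ in $L^{n/m}$, so
\begin{equation}\label{eq:L1}
(r^1)^m\to(1-s)^m\qquad\text{in }L^1\big([0,\tfrac12]\times\Sph^m\big).
\end{equation}

\emph{Step 3: the curvature along a needle.} Let $(s,\omega)\in G$ with $s\le\frac12$. Write the needle as $(t,y(t))$ and put $\theta:=\theta^1$. We have $|y'|\le1+o(1)$ and $|y(1)|\ge(1-o(1))(1-s)$. Hence, uniformly over these needles,
\[
\int_s^1|y'-\theta|^2\,dt=\int_s^1|y'|^2\,dt-2|y(1)|+(1-s)=o(1).
\]
Let $f(\theta):=\max\{B(L_\theta,L_\theta),0\}$, where $L_\theta=(1,\theta)$. Along the needle, $L=\frac{dt}{d\lambda}X$ with $X=(1,y')$. The two lower bounds on the Ricci curvature give
\[
\Ric(L,L)^{1/2}\ge\eps_k\,\frac{dt}{d\lambda}\,\max\{B_k(X,X),0\}^{1/2}.
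\]
Integrating and using the Cauchy--Schwarz inequality, we find for $s<c<\tilde c\le1$ that
\begin{equation}\label{eq:CS}
(\ell^{\tilde c}-\ell^c)\int_{\ell^c}^{\ell^{\tilde c}}\Ric(L,L)\,d\lambda\ \ge\ \eps_k^2\big((\tilde c-c)^2f(\theta)-o(1)\big).
\end{equation}

\emph{Step 4: conclusion.} Fix $N\in\mathbb N$. By \eqref{eq:inmeasure}, after discarding a set of rays of measure $o(1)$, all rays with $s\le\frac12$ are needles that satisfy, uniformly,
\[
r(\ell)/\ell=1-o(1),\qquad\ell^{i/N}=i/N-s+o(1)\quad\text{whenever }s<i/N\le1 .
\]
For these needles, Lemma~\ref{lem:oneD} and \eqref{eq:CS} give $d(s,\omega)\ge\eps_k^2\big(W_N(s)f(\theta)-o(1)\big)$, where
\[
W_N(s):=\frac1N\sum_{s<i/N<1}\min\Big\{w_{1-s}(\lambda):\ \frac iN\le s+\lambda\le\frac{i+1}N\Big\}.
\]
For the discarded needles we use $d\ge0$. By Lemma~\ref{lem:smooth}, followed by \eqref{eq:L1} and \eqref{eq:projection},
\[
\liminf_{k\to\infty}\eps_k^{-2}D(g_k)\ge\liminf_{k\to\infty}\int_0^{1/2}W_N(s)\int_{G_s}f(\theta)\,d\omega\,ds\ge\int_0^{1/2}W_N\,ds\int_{\Sph^m}f\,d\omega .
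\]
As $N\to\infty$, the Riemann sums $W_N(s)$ converge uniformly to $(1-s)^{n+2}/(2m(n+2))$, by \eqref{eq:weight}. Since $\int f\,d\omega\ge\Omega\langle B\rangle_{\partial_t}$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The first statement was proved in Section~\ref{ss:proofs}. For the second, fix $p$ and a unit timelike vector $T$ at $p$, and choose $g_0$ and coordinates as in the proof of Theorem~\ref{thm:main3}(iii). Take $\eps_k\searrow0$, and choose $j_k\to\infty$ so fast that $\|g_{j_k}^{\eps_k}-g_0^{\eps_k}\|=o(\eps_k^2)$. The metrics $g_{j_k}^{\eps_k}$ satisfy the assumptions of Proposition~\ref{prop:lower} with $B_k=\kappa_{j_k}^{\eps_k}$ and $B=\kappa|_p$. Combining that proposition with Proposition~\ref{prop:key} and Lemma~\ref{lem:expansion}, we get
\[
c_n\langle\kappa|_p\rangle_T\le\liminf_{k\to\infty}\eps_k^{-2}D(g_{j_k}^{\eps_k})\le c_n\langle\Ric_g|_p\rangle_T .
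\]
As $T$ is arbitrary, Lemma~\ref{lem:average} shows that $\Ric_g-\kappa$ is non-negative on the null vectors at $p$.
\end{proof}

We conclude with the consequence for the Einstein equations. Let $\mathrm{Ein}_g$ denote the Einstein tensor of $g$.

\begin{corollary}\label{cor:backreaction}
Let $g_j$ be smooth solutions of $\mathrm{Ein}_{g_j}+\Lambda_jg_j=8\pi\mathcal T_j$, with arbitrary constants $\Lambda_j$, and suppose that $\mathcal T_j$ is non-negative on $g_j$-null vectors. If $g_j$ converges locally uniformly to a $C^2$ Lorentzian metric $g$, then $\mathrm{Ein}_g$ is non-negative on null vectors. If moreover $\mathcal T_j\to\mathcal T$ locally uniformly, then so is the backreaction $\mathrm{Ein}_g-8\pi\mathcal T$.
\end{corollary}

\begin{proof}
On null vectors the Einstein and Ricci tensors agree and the cosmological term vanishes. Apply Theorem~\ref{thm:main1}, with $\kappa_j=8\pi\mathcal T_j$ for the second claim.
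\end{proof}

For instance, a Robertson--Walker metric with scale factor $a$, Hubble rate $H=\dot a/a$ and spatial curvature $K$ violates the NEC wherever $\dot H>K/a^2$. Near such a point it is not a uniform limit of solutions whose matter satisfies the NEC, however inhomogeneous these are. This applies to spatially flat phantom cosmologies and to spatially flat bounces.

\begin{remark}
Let $(P,h)$ be a Riemannian surface of constant curvature $K$. The product $g\oplus h$ satisfies the NEC if and only if $\Ric_g(T,T)\ge-K$ for all unit timelike $T$. So Theorem~\ref{thm:main1} contains, for $C^2$ limits, the known stability of timelike Ricci lower bounds under uniform convergence \cite{MRS}.
\end{remark}

\end{document}
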